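# The ends of singly periodic minimal surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a properly embedded minimal surface in $\mathbb R^2\times S^1$ has at most two limit ends, with no assumption on its genus, curvature or area growth. When there are infinitely many ends, all but at most two of them are asymptotic to flat annuli. When there are two limit ends, these annuli are parallel and the surface is recurrent. Together with known examples, this determines the orientable topological types of finite genus with infinitely many ends that occur.

## 1. Introduction

Let $T$ be a translation of $\mathbb R^3$. A properly embedded minimal surface invariant by $T$ descends to $N=\mathbb R^3/T$. We take $T=(0,0,1)$, so that $N=\mathbb R^2\times S^1$. We write the points of $N$ as $(z,x_3)$, with $z=(x_1,x_2)$, and we put $r=|z|$.

W. H. Meeks and H. Rosenberg [14] described the ends of such a surface when its topology in $N$ is finite. They are planar, helicoidal, or of *Scherk type*, that is, asymptotic to the product of a half-line with $S^1$. The basic examples with Scherk-type ends are the saddle towers of H. Karcher [9], which J. Pérez and M. Traizet [18] characterized among the surfaces of genus zero.

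A surface in $N$ may also have infinitely many ends. An end which is not isolated in the space of ends is called a *limit end*. L. Mazet, M. Rodríguez and M. Traizet [11] constructed saddle towers with one limit end. The doubly periodic KMR examples lift to surfaces of genus zero in $N$ with two limit ends, and Mazet and Traizet [12] added handles to them. L. Hauswirth, F. Morabito and M. Rodríguez [7] obtained, by an end-to-end construction, examples of every finite genus with one limit end, and of every positive genus with two.

It is natural to ask whether further gluings can produce three or more limit ends, or a Cantor set of ends. In $\mathbb R^3$, P. Collin, R. Kusner, W. H. Meeks and H. Rosenberg [4] excluded this by means of the linear ordering of the ends by height [6]. In $N$, Scherk-type ends may point in many different directions, and there is no such ordering. Nevertheless the answer is the same.

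**Theorem 1.1.** *A connected, properly embedded minimal surface in $N$ has at most two limit ends. In particular, it has countably many ends.*

*An orientable surface of finite genus with infinitely many ends can be properly and minimally embedded in $N$ if and only if it has one or two limit ends.*

Thus the examples above exhaust the orientable topological types of finite genus with infinitely many ends.

Theorem 1.1 comes from a geometric description of the ends. For an end $e$, let $D(e)$ be the set of limits of $z/|z|$ along sequences converging to $e$. It is a decreasing intersection of compact connected subsets of the unit circle, so it is a point, a closed arc or the whole circle. We call its length the *angle* of $e$.

We say that $e$ is a *Scherk end of multiplicity $Q\in\mathbb N$* if, after a rigid motion of the $z$-plane, it has a representative $E$ with two properties:

- $x_1\to+\infty$ and $x_2\to0$ at infinity on $E$;
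- the translates $E-te_1$ converge as varifolds, when $t\to+\infty$, to $\{x_2=0\}$ with multiplicity $Q$.

We shall see that $Q=1$ exactly when $e$ has finite genus, and that $e$ is then a Scherk-type end in the usual sense.

**Theorem 1.2.** *Let $M\subset N$ be a connected, properly embedded minimal surface with more than one end. Then one of the following holds.*

**(A)** *$M$ has finitely many ends, and the area of each of them in $\{r\le R\}$ is comparable to $R^2$.*

**(B)** *The sets $D(e)$ have pairwise disjoint interiors, and every end of angle less than $\pi$ is an isolated Scherk end of some multiplicity. In particular, all ends but at most two are of this kind.*

The surfaces with two limit ends constructed in [7, 12] have parallel Scherk-type ends. This is forced.

**Theorem 1.3.** *Let $M\subset N$ be a connected, properly embedded minimal surface with two limit ends. Then all its other ends are Scherk ends asymptotic to mutually parallel flat annuli. Moreover, $M$ is recurrent for Brownian motion, so every positive harmonic function on $M$ is constant.*

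W. H. Meeks and M. Wolf [15] classified the periodic minimal surfaces with the area growth of two planes, and Y. Bi [2] has recently removed the periodicity assumption from their theorem. Our argument gives the asymptotic shape of a singly periodic surface with the area growth of any finite number of planes.

**Theorem 1.4.** *Let $M\subset N$ be a properly embedded minimal surface with $\operatorname{Area}(M\cap\{r\le R\})=O(R)$. Then $M$ has finitely many ends, and each is a Scherk end of some multiplicity $Q_i$. If $u_i$ are their directions, then $\sum Q_iu_i=0$. In particular, the lifted surface lies at bounded distance from a finite union of half-planes of $\mathbb R^3$, and is asymptotic to it as $r\to\infty$.*

These results fall short of a complete classification in two respects. We do not decide whether a Scherk end of multiplicity $Q>1$ exists; it would have infinite genus. Nor do we classify the surfaces of genus zero with one limit end up to congruence.

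Two of our tools are borrowed. Separating ends by stable minimal surfaces is a technique of [3, 6, 14]. The superharmonic function of Section 4 is modelled on those of [4], and the proof of recurrence follows the scheme of that paper. What takes the place of the ordering by height is the following principle: a convex sector carries finite flux, so a limit end must occupy an angle of at least $\pi$.

The paper is organized as follows. In Section 2 we describe the annular ends that will serve as barriers. Section 3 studies surfaces of linear area growth and surfaces lying over a convex sector. In Section 4 we show that a planar or helicoidal barrier leaves room for only finitely many ends. The barriers are constructed in Section 5, and the theorems are proved in Section 6.

Throughout, $\nabla$ and $\Delta$ are the gradient and Laplacian of the minimal surface under consideration, and $n$ is its unit normal, defined up to sign. If $F$ is a function on $N$, then $\Delta F$ is the trace of the Hessian $D^2F$ on the tangent plane. In particular $x_1$ and $x_2$ are harmonic, and
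$$|\nabla x_1|^2+|\nabla x_2|^2\ge1. \tag{1.1}$$

## 2. Annular ends of finite total curvature

The following lemma is essentially contained in [14]. We prove it in the form we need, since our ends need not belong to a surface without boundary. We denote by $\mathrm{II}$ the second fundamental form.

**Lemma 2.1.** *Let $A\subset N$ be a properly embedded minimal annulus with compact boundary and finite total curvature. After removing a compact set, one of the following holds.*

**(S)** *$A$ is a graph over the product of a half-line with $S^1$, and is asymptotic to this flat annulus.*

**(H)** *The map $z:A\to\{r\ge R_0\}$ is a finite covering, and there are a unit vector $\nu$ with $\nu\cdot T\neq0$ and $\alpha\in(0,1]$ such that*
$$|n-\nu|+r\,|\mathrm{II}|\le Cr^{-\alpha}\quad\text{on }A. \tag{2.1}$$

**Proof.** The annulus is conformally a punctured disk $\{0<|w|\le1\}$, and its Weierstrass data extend meromorphically to $w=0$ [17]. Let $\nu$ be the limit normal. Write the lifted immersion as $(\zeta,h)\in\nu^\perp\times\mathbb R\nu$, and identify $\nu^\perp$ with $\mathbb C$. Then, up to normalization,
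$$\zeta=\overline{\int\eta}-\int g^2\eta,\qquad h=2\operatorname{Re}\int g\eta .$$
Here $g(0)=0$ and, by completeness, $\eta$ has a pole of some order $m\ge1$.

Suppose $m=1$. Then $h$ has a limit at $w=0$, and $\zeta=\bar c\log\bar w+c'+O(|w|)$ with $c\ne0$. The period around the puncture is a nonzero multiple of $T$. So $A$ is a graph over a finite cover of the product of a half-line with $S^1$, and is smoothly asymptotic to it. Since $A$ is embedded, its sheets are ordered, and the cover has degree one. This is (S).

Suppose $m\ge2$. On each branch, $|\zeta|$ is comparable to $|w|^{1-m}$ and $h=o(|\zeta|)$. Over disks of radius comparable to $|\zeta|$, the lifted end consists of graphs $h=u(\zeta)$ with
$$|Du|\simeq|g|,\qquad |D^2u|\le C|g|/|\zeta| .$$
Also $|g|\le C|\zeta|^{-\alpha}$ for some $\alpha\in(0,1]$.

Assume that $\nu\cdot T=0$. Then $T\in\nu^\perp$, and on each local graph
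$$u(\zeta+T)-u(\zeta)=T\cdot Du+O(|g|/|\zeta|).$$
If $g\equiv0$, this difference vanishes. Otherwise the direction of $Du$ winds around the origin as $w$ runs over a small circle. The difference then takes both signs, so it vanishes somewhere. In either case two distinct points of $A$ have the same image in $N$, which is impossible.

Therefore $\nu\cdot T\ne0$, and $z$ restricts to an isomorphism on $\nu^\perp$. It follows that $r$ is comparable to $|\zeta|$, and that $z|_A$ is a proper local diffeomorphism near the puncture. This is (H). $\square$

Case (H) includes planar, catenoidal and helicoidal ends.

## 3. Surfaces with linear area growth

In this section $E\subset N$ is a properly embedded minimal surface with compact, possibly empty, boundary. It may be disconnected and of infinite genus.

We start with a lower bound. Let $p\in E$ and $\rho\ge2$, and assume that the cylinder $C=\{|z-z(p)|\le\rho\}$ misses $\partial E$. By the maximum principle, the component of $E\cap C$ containing $p$ reaches $\partial C$. Choose points of this component with $|z-z(p)|=0,1,2,\dots$, and apply the monotonicity formula in the disjoint balls of radius $1/2$ about them. The component has area at least
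$$c_0\,\rho,\qquad c_0>0\ \text{universal}. \tag{3.1}$$

### 3.1. Convex sectors

**Lemma 3.1.** *Suppose that $|x_2|\le Lx_1$ on $E$ outside a compact set. Then $\operatorname{Area}(E\cap\{r\le R\})=O(R)$.*

**Proof.** The function $x_1$ is proper and harmonic. So for regular values $t\ge t_0$ the flux $\Phi=\int_{\{x_1=t\}}|\nabla x_1|$ is finite and independent of $t$. By the coarea formula,
$$\int_E\chi(x_1)|\nabla x_1|^2=\Phi\int\chi(t)\,dt \tag{3.2}$$
for every $\chi$ with compact support in $(t_0,\infty)$.

Choose $\chi$ equal to $1$ on $[R,2R]$ and supported in $[R/2,4R]$, with $|\chi'|\le C/R$. Multiplying $\Delta x_2=0$ by $\chi(x_1)^2x_2$ and integrating by parts gives
$$\int_E\chi^2|\nabla x_2|^2\le4\int_E x_2^2\,\chi'^2\,|\nabla x_1|^2. \tag{3.3}$$
By (3.2), the right side is at most $CL^2\Phi R$. Now (1.1) shows that $E\cap\{R\le x_1\le2R\}$ has area $O(R)$. Summing over dyadic values of $R$ proves the lemma. $\square$

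### 3.2. The direction of an end

**Lemma 3.2.** *If $\operatorname{Area}(E\cap\{r\le R\})=O(R)$, then $E$ has finitely many ends, and $D(e)$ is a point for each of them.*

**Proof.** By (3.1), each end has area at least $cR$ in $\{r\le R\}$ for large $R$, with $c>0$ universal. Hence there are finitely many ends.

Let $(r,\theta)$ be polar coordinates in the $z$-plane, and let $e_\theta$ be the angular unit vector. Put
$$\tau^2=1-(n\cdot e_\theta)^2,$$
so that $\tau$ is the length of the tangential part of $e_\theta$. For a smooth function $\varphi$ on the unit circle, set $\psi=r\varphi(\theta)$. Then $D^2\psi=r^{-1}(\varphi+\varphi'')\,e_\theta\otimes e_\theta$, so
$$\Delta\psi=(\varphi+\varphi'')\frac{\tau^2}{r}. \tag{3.4}$$

First take $\varphi=1$. The flux $\int_{\{r=R\}}|\nabla r|$ is nondecreasing in $R$, and its averages over $[R,2R]$ are bounded by the area hypothesis. Therefore
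$$\int_{E\cap\{r\ge R_0\}}\frac{\tau^2}{r}<\infty. \tag{3.5}$$

For general $\varphi$, it follows from (3.4) and (3.5) that the flux of $\nabla\psi$ through $\{r=R\}$ has a limit $\ell(\varphi)$ as $R\to\infty$. Hence, for $\chi\in C_c^\infty(0,\infty)$,
$$\frac1R\int_E\chi(r/R)\,\nabla r\cdot\nabla\psi\longrightarrow\ell(\varphi)\int\chi .$$

We have $\nabla r\cdot\nabla\psi=\varphi+O(\tau)$. By (3.5), the area bound and the Cauchy–Schwarz inequality, the term $O(\tau)$ does not contribute to the limit. So $\ell$ is given by a finite measure $\mu$ on the circle. Moreover, the images of the measures $R^{-1}d\mathrm{Area}$ under the maps $z/R$ converge to $dr\otimes\mu$ on the punctured plane.

Let $p_k\in E$ be such that $R_k=r(p_k)\to\infty$ and $z(p_k)/R_k\to u$. Apply (3.1) with $\rho=\delta R_k$, for a fixed small $\delta>0$. In the limit, the closed disk of radius $2\delta$ about $u$ has $(dr\otimes\mu)$-measure at least $c_0\delta$. Letting $\delta\to0$ gives $\mu(\{u\})\ge c_0/4$.

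There are only finitely many such directions $u$. Since $D(e)$ is connected, it is a point. $\square$

### 3.3. The asymptotic annulus

**Proposition 3.3.** *If $\operatorname{Area}(E\cap\{r\le R\})=O(R)$, then each end of $E$ is a Scherk end of some multiplicity $Q$. Its flux vector is $Qu$, where $u$ is its direction. It has finite genus if and only if $Q=1$.*

**Proof.** By Lemma 3.2, we may assume that $E$ has one end, and that $x_1\to+\infty$ and $x_2=o(x_1)$ along it.

*Step 1. The function $x_2$ is bounded.* Let $b(t)$ be the maximum of $x_2$ on $E\cap\{x_1=t\}$. Apply the maximum principle to $x_2$ minus an affine function of $x_1$, on the compact sets $E\cap\{t_1\le x_1\le t_2\}$. It shows that $b$ is convex for large $t$. Since $b(t)=o(t)$, the function $b$ is nonincreasing. The same argument applies to $-x_2$.

*Step 2. Limits of translates are unions of flat annuli.* Use (3.3) with a cutoff equal to $1$ on $[t_0+1,R]$, rising from $0$ on $[t_0,t_0+1]$ and decreasing linearly to $0$ on $[R,2R]$. Since $x_2$ is bounded, we obtain
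$$\int_E|\nabla x_2|^2<\infty. \tag{3.6}$$

By (1.1), (3.2) and (3.6), the translates $E-te_1$ have locally bounded area. By Allard's compactness theorem [1], every sequence $t_k\to\infty$ has a subsequence along which they converge to a stationary integral varifold. The monotonicity formula shows that the supports converge locally in Hausdorff distance.

By (3.6), the tangent planes of the limit are orthogonal to $e_2$. Stationarity then makes its mass invariant under translations orthogonal to $e_2$. Being integral, the limit is a finite sum
$$\sum_jQ_j\,\{x_2=c_j\},\qquad Q_j\in\mathbb N. \tag{3.7}$$

*Step 3. The limit is unique.* Let $F$ be a smooth convex function, and set
$$G(t)=\int_{\{x_1=t\}}F(x_2)\,|\nabla x_1| .$$
For $\chi\ge0$ smooth with compact support in $(t_0,\infty)$,
$$\int\chi''G\,dt=\int_EF(x_2)\,\Delta\big(\chi(x_1)\big)=\int_E\chi(x_1)\,F''(x_2)\,|\nabla x_2|^2\ge0 .$$
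So $G$ agrees almost everywhere with a convex function. It is bounded by Step 1, and hence has a limit at $+\infty$.

Averaging $G$ over $[t_k,t_k+1]$ identifies this limit with $\sum_jQ_jF(c_j)$. Since $F$ is arbitrary, (3.7) does not depend on the sequence.

Consequently, for large $t$ the set $E\cap\{x_1\ge t\}$ lies in disjoint thin slabs about the planes $\{x_2=c_j\}$, and is unbounded in each of them. As $E$ has one end, there is only one plane. Thus the end is a Scherk end of some multiplicity $Q$.

The flux of $x_i$ through $\{x_1=t\}$ is constant in $t$, and equals $\int_{\{t\le x_1\le t+1\}}\nabla x_1\cdot\nabla x_i$. Letting $t\to\infty$ gives the flux vector $Qe_1$.

*Step 4. Finite genus.* If $Q=1$, Allard's regularity theorem shows that the end is a graph over a flat annulus.

Conversely, an isolated end of finite genus is an annulus. It carries the proper harmonic function $x_1$, so it is conformally a punctured disk, and the holomorphic form $\partial x_1$ has a simple pole at the puncture. Since $x_2$ is bounded, $\partial x_2$ is regular there. The relation $\sum(\partial x_i)^2=0$ then shows that $\partial x_3$ has a simple pole. We are in the case $m=1$ of the proof of Lemma 2.1, so $Q=1$. $\square$

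**Corollary 3.4.** *An end of angle less than $\pi$ of a properly embedded minimal surface in $N$ is isolated, and is a Scherk end of some multiplicity.*

**Proof.** After a rotation, some representative of the end lies in $\{|x_2|\le Lx_1\}$. Apply Lemmas 3.1 and 3.2 and Proposition 3.3 to it. $\square$

## 4. Surfaces trapped by a planar or helicoidal end

**Proposition 4.1.** *Let $A$ be an end of type (H). Let $E\subset N$ be a properly embedded minimal surface with compact boundary, disjoint from $A$. Then $E$ has finitely many ends, and the area of each of them in $\{r\le R\}$ is comparable to $R^2$.*

**Proof.** We may restrict $E$ to a region where $r$ is large.

Lift a point $p\in E$ to $\mathbb R^3$ and move down the vertical line through it. Within distance one we meet a first sheet of the lift of $A$. This sheet is a graph over the disk of radius $r(p)/2$ about $z(p)$.

Let $f(p)\in(0,1]$ be the distance from $p$ to that sheet. Since $E$ misses $A$, and the sheets have small curvature by (2.1), $f$ is a well defined smooth function near $E$.

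The ambient gradient of $f$ is the unit normal of the sheet at the nearest point. Therefore the angle $\vartheta$ between the tangent plane of $E$ and $\nu^\perp$ satisfies
$$\vartheta\le C\big(|\nabla f|+r^{-\alpha}\big). \tag{4.1}$$

The Hessian $D^2f$ has norm $O(r^{-1-\al})$, with $\al=\alpha$, and vanishes on the ambient gradient of $f$. Because $A$ is minimal, its full trace is $O(r^{-2-2\alpha})$. Subtracting $D^2f(n,n)$ from this trace, we get
$$|\Delta f|\le Cr^{-1-\alpha}|\nabla f|^2+Cr^{-2-2\alpha}.$$
So, for large $r$,
$$\Delta(f^2)\ge\tfrac32|\nabla f|^2-Cr^{-2-2\alpha}. \tag{4.2}$$

Let $\rho$ be the norm of $z$ for the Euclidean structure on $\mathbb R^2$ that makes $z|_{\nu^\perp}$ an isometry. It is comparable to $r$. The traces on $\nu^\perp$ of the Hessians of $\log\rho$ and $\rho^{-\beta}$ are $0$ and $\beta^2\rho^{-2-\beta}$. Taking $\beta=\alpha/2$, we find
$$\Delta\big(\log\rho-\rho^{-\beta}\big)\le C\vartheta\rho^{-2}-\beta^2\rho^{-2-\beta}. \tag{4.3}$$

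Now define
$$h=\log\rho-\rho^{-\beta}-f^2 .$$
Combine (4.1), (4.2) and (4.3) with the inequality $C|\nabla f|\rho^{-2}\le\frac12|\nabla f|^2+C'\rho^{-4}$. For large $\rho$, the term $-\beta^2\rho^{-2-\beta}$ absorbs all the remaining powers of $\rho$, and we obtain
$$\Delta h\le-|\nabla f|^2. \tag{4.4}$$

The function $h$ is proper on $E$, since $h-\log\rho$ is bounded. By (4.4), the nonnegative flux $\int_{\{h=t\}}|\nabla h|$ is nonincreasing for $t\ge t_0$. If $\Phi$ is its value at $t_0$, then
$$\int_{\{h\ge t_0\}}|\nabla f|^2\le\Phi,\qquad \int_{\{t\le h\le t+s\}}|\nabla h|^2\le s\,\Phi. \tag{4.5}$$

Where $|\nabla f|$ is small, (4.1) shows that $|\nabla\rho|$ is close to $1$. Hence, everywhere far out on $E$,
$$\rho^{-2}\le C\big(\rho^{-2}|\nabla\rho|^2+|\nabla f|^2\big)\le C\big(|\nabla h|^2+|\nabla f|^2\big).$$
Together with (4.5), this gives
$$\operatorname{Area}\big(E\cap\{R\le\rho\le2R\}\big)\le CR^2. \tag{4.6}$$

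It remains to bound the area of each end from below. For $R$ large, take a point $p$ of the end with $\rho(p)=3R/2$. Lift it to $\mathbb R^3$, and consider the component through $p$ of the lifted surface in the ball of radius $cR$ about $p$. Here $c>0$ is small and depends only on $\nu$.

By the monotonicity formula, this component has area at least $\pi c^2R^2$. It lies between two consecutive sheets of the lift of $A$. Since that lift is invariant by $T$, the component projects injectively to $N$.

Thus each end contributes at least $\pi c^2R^2$ to the left side of (4.6). This bounds the number of ends and completes the proof. $\square$

## 5. Separation of the ends by stable surfaces

Let $M\subset N$ be connected, properly embedded, minimal and nonflat. In this section we assume that $M$ separates $N$, and we let $W^+$ and $W^-$ be the closures of the two components of $N\setminus M$.

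We recall the standard construction of barriers. Let $E\subset M$ be a smooth subdomain with compact boundary. Exhaust $E$ by compact domains. For each of them, solve the Plateau problem in $W^\pm$, among surfaces with the same boundary which together with it bound a region. The boundary of $W^\pm$ is minimal and so acts as a barrier.

A subsequence of the solutions converges to a properly embedded, two-sided, stable minimal surface $\Sigma^\pm\subset W^\pm$ with $\partial\Sigma^\pm=\partial E$. Moreover, $\Sigma^\pm\cup E$ bounds a region $U^\pm\subset W^\pm$. See [3, 6, 14], and [16, 20] for the existence and regularity theory. We use three further facts.

1. By the maximum principle, a component of $\Sigma^\pm$ either is contained in $M$ or meets $M$ only along its boundary.
2. We need only the components that meet $\partial E$. Any other component inside $W^\pm$ would lift to a properly embedded minimal surface disjoint from the lift of $M$. This is excluded by the strong halfspace theorem [8].
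3. By the theorem of D. Fischer-Colbrie [5], a complete two-sided stable minimal surface with compact boundary in a flat 3-manifold has finite total curvature. In particular, it has finitely many ends, all annular.

Consider finitely many disjoint ends of type (S). Outside a large cylinder, their complement has one component between each two consecutive ends. We call these components *sectors*. The projection of a sector lies at bounded distance from a planar sector, possibly of angle zero. The angles of the sectors add up to $2\pi$.

**Proposition 5.1.** *Suppose that $M$ does not satisfy alternative (A) of Theorem 1.2, and let $e\ne e'$ be two of its ends. Then one of the following holds.*

**(i)** *One of $e,e'$ is an annular end of type (S).*

**(ii)** *There are finitely many ends of type (S), disjoint from one another and from $M$, such that $e$ and $e'$ have representatives in two different sectors.*

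*In both cases $D(e)$ and $D(e')$ have disjoint interiors. If $D(e')$ is not the whole circle, then $D(e)$ misses the interior of $D(e')$.*

**Proof.** Choose a compact connected subdomain $K\subset M$ that separates $e$ from $e'$. Let $E$ be the closure of the component of $M\setminus K$ containing $e$. Then both $E$ and $M\setminus E$ are connected. Construct $\Sigma^\pm$ as above.

Lemma 2.1 applies to every end $A$ of $\Sigma^\pm$. Such an end is either disjoint from $M$ or is itself an end of $M$. In both cases, the remaining part of $M$ is disjoint from $A$ outside a compact set. If $A$ were of type (H), Proposition 4.1 would show that $M$ satisfies (A). So all the ends of $\Sigma^\pm$ are of type (S).

If a component of $\Sigma^\pm$ is contained in $M$, then it is $E$ or the closure of $M\setminus E$. Hence $e$ or $e'$ is one of its ends, which is (i).

Otherwise, outside a compact set, the region $U^+\cup U^-$ has boundary $\Sigma^+\cup\Sigma^-$, contains $E$, and misses $M\setminus E$. Both this region and its complement are unbounded. As $N$ has one end, $\Sigma^+\cup\Sigma^-$ is noncompact. Its ends are disjoint, and both the region and its complement are unions of sectors. This is (ii).

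In case (ii), $D(e)$ and $D(e')$ lie in the closed arcs of directions of two different sectors. This proves the last two assertions.

In case (i), one of the two sets is a point, so the interiors are disjoint. If $D(e')$ is that point, nothing more is needed. If $e$ is the end of type (S), with direction $u$, then $e'$ has a representative in the single sector obtained by cutting along $e$. The limits of the polar angle along $e'$ then form a subinterval of an interval of length $2\pi$, whose endpoints both correspond to $u$. So $u$ can be interior to $D(e')$ only if $D(e')$ is the whole circle. $\square$

## 6. The proofs of the theorems

A connected, properly embedded flat minimal surface in $N$ is a plane or an annulus. The theorems are clear for these, so we assume that $M$ is not flat.

We may also assume that $M$ separates $N$ when we apply Proposition 5.1. Indeed, the full preimage of $M$ in $\mathbb R^3$ is connected by [8], and it separates $\mathbb R^3$ into two components. Both are preserved by $2T$. Hence the preimage $\widehat M$ of $M$ in $\mathbb R^3/2T$ is connected and separating.

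Every end $e$ of $M$ is the image of one or two ends of $\widehat M$. Their representatives have the same projection to the $z$-plane as those of $e$. So alternative (A), and every statement about these projections, passes from $\widehat M$ to $M$.

### 6.1. The proof of Theorem 1.2

Suppose that (A) fails. By Proposition 5.1, the sets $D(e)$ have pairwise disjoint interiors. Therefore at most two of them have length at least $\pi$. By Corollary 3.4, every other end is an isolated Scherk end of some multiplicity. $\square$

### 6.2. The proof of Theorem 1.1

If $M$ has finitely many ends, there is nothing to prove. Otherwise alternative (B) holds. Every limit end has angle at least $\pi$, so there are at most two. The isolated points of the space of ends form a countable set, so the space of ends is countable.

By the classification of noncompact surfaces [19], an orientable surface of finite genus is determined by its genus and its space of ends. A compact metrizable space with exactly one limit point is a convergent sequence. One with exactly two limit points is a disjoint union of two convergent sequences.

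So for each genus $k\ge0$ there are just two topological types with infinitely many ends that are compatible with the first assertion. The type with one limit end is realized for all $k\ge0$ in [7, Theorem 1.3]. The type with two limit ends is realized for $k\ge1$ in [7, Theorem 1.2], and for $k=0$ by the lifts of the KMR examples. $\square$

### 6.3. The proof of Theorem 1.3

Let $e_+$ and $e_-$ be the limit ends. Their angles are at least $\pi$, and the arcs $D(e_\pm)$ have disjoint interiors. Hence these arcs are complementary closed half-circles. After a rotation, their common endpoints are $\pm e_1$.

By Proposition 5.1, the directions of any other end avoid the interiors of both half-circles. By Corollary 3.4, such an end is a Scherk end with direction $e_1$ or $-e_1$. This proves the first assertion.

Now apply Proposition 5.1 to $e_+$ and $e_-$. Neither is annular, so (ii) holds. The two sectors containing them have angle at least $\pi$, hence exactly $\pi$. Each is bounded by two ends asymptotic to flat annuli with directions $e_1$ and $-e_1$. So, after labelling, $e_\pm$ has a representative $E_\pm$ contained in the half-space $\{\pm x_2\ge-C\}$.

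By [4, Theorem 3.1], a properly immersed minimal surface with boundary contained in a half-space of $\mathbb R^3$ is parabolic. That is, Brownian motion on it reaches the boundary almost surely. Applying this to the lifts, we see that $E_+$ and $E_-$ are parabolic.

The ends of $M$ outside $E_+\cup E_-$ form a compact set of isolated points, so they are finite in number. Each of them has a representative on which $x_1$ or $-x_1$ is a proper harmonic function, and is therefore parabolic.

Thus Brownian motion on $M$ returns almost surely to a fixed compact set, and $M$ is recurrent. A positive harmonic function on a recurrent surface is constant. $\square$

**Remark 6.1.** The lift of such a surface to $\mathbb R^3$ is an abelian cover of a recurrent surface. By a theorem of T. Lyons and D. Sullivan [10], it has no nonconstant bounded harmonic functions.

### 6.4. The proof of Theorem 1.4

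Lemma 3.2 and Proposition 3.3, applied to $E=M$, show that there are finitely many ends, each a Scherk end with flux vector $Q_iu_i$. Since $x_1$ and $x_2$ are harmonic, these fluxes add up to zero.

Outside a cylinder $\{r\le R_0\}$, the lift of each end is asymptotic to a half-plane. The part inside the cylinder lies at bounded distance from any one of these half-planes. $\square$
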